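\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{A Lefschetz theorem for tautological Gromov--Witten classes}
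\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Levine and Pandharipande conjectured that Gromov--Witten classes are
tautological. We prove that the conjecture passes from any smooth projective
variety to its complete intersections of dimension at least three with
hypersurfaces of degree at least two, in all genera and for all insertions.
It follows for such complete intersections in every smooth projective toric
variety and every rational homogeneous space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The Gromov--Witten classes of a smooth projective variety are obtained by
pushing virtual classes of stable maps forward to the moduli space of curves.
Levine and Pandharipande \cite{LP} proposed that they always lie in the
tautological ring, although this ring misses all odd cohomology and some
algebraic classes \cite{GP2}. The conjecture holds for toric varieties and
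homogeneous spaces \cite{GP1} and for curves \cite{FP,Ja}. Further progress
has come from the degeneration formula \cite{Li,KLR}. Arg\"uz, Bousseau,
Pandharipande and Zvonkine \cite{ABPZ} treated complete intersections in
projective space and asked about those in toric varieties and homogeneous
spaces. Maulik and Ranganathan \cite{MR} showed that the conjecture passes
from the strata of a semistable degeneration to its general fibre. They
deduced it for toric complete intersections whose Newton polytopes have
regular unimodular triangulations.

These proofs break a hypersurface into pieces that are already understood.
In a general ambient variety there are no such pieces. We prove in
Theorem~\ref{main} that none are needed: if the conjecture holds for
$Y\subset\PP^M$, then it holds for the smooth sections of $Y$ of dimension at
least three by hypersurfaces of degree at least two. Nothing else is assumed
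about $Y$, and in particular nothing about its hyperplane sections.
Theorem~\ref{ample} covers arbitrary ample divisors, including hyperplane
sections, under a numerical condition.

In genus zero, the virtual class of a hypersurface section is an Euler class
on the ambient moduli space \cite{KKP}. In genus $g$, Fan and Lee \cite{FL}
found a recursion by localization for curves that have intersection number
greater than $2g-2$ with the hypersurface. Our \S\ref{sec-graphs} is their
argument, extended to vanishing cohomology. The remaining degrees correspond
to the effective invariants of Chen, Janda and Ruan \cite{CJR}, who observed
that these often vanish for dimension reasons. We combine such a dimension
count with adjunction theory. For quadric sections, the count works as soon as
$K_Y+(\dim Y-2)H$ is nef, and the pairs $(Y,H)$ for which this fails are
classified. In the borderline case some invariants remain undetermined, but
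the classes are tautological whatever their values. The exceptional pairs are
treated by birational geometry and the degeneration formula.

We do not prove the conjecture in general. Our method also leaves open
complete intersection surfaces, and hyperplane sections that violate the
condition of Theorem~\ref{ample}.

\subsection{Conventions}
We work over $\CC$, and cohomology has rational coefficients. Varieties are
smooth and projective unless they are total spaces or special fibres of
degenerations. Disconnected varieties are treated component by component. We
write line bundles additively and suppress signs that come from permuting odd
classes.

If $2g-2+m\le0$, then $\Mbar_{g,m}$ denotes a point, and every class on it
counts as tautological. To \emph{glue} classes along a graph means to push
their exterior product forward under the map that identifies markings along
the edges and then stabilizes. Gluing preserves tautological classes.

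\section{Setup and the main result}

\subsection{Gromov--Witten classes}
Let $V$ be a variety, $\beta\in H_2(V,\ZZ)$, and
$\st\colon\Mbar_{g,m}(V,\beta)\to\Mbar_{g,m}$ the stabilization map. For
$\gamma_1,\dots,\gamma_m\in H^*(V)$ put
\[
\Omega^V_{g,\beta}(\gamma_1,\dots,\gamma_m)
=\st_*\Big(\prod_{i}\ev_i^*\gamma_i\cap[\Mbar_{g,m}(V,\beta)]^\vir\Big)
\in H^*(\Mbar_{g,m}).
\]

\begin{definition}
The variety $V$ has \emph{property} (T) if all these classes are tautological.
When an ample class on $V$ has been fixed, $V$ has \emph{property}
$(\mathrm T_e)$ if this holds for all $\beta$ of degree at most $e$.
\end{definition}

Property (T) is invariant under deformation. Every variety has
$(\mathrm T_0)$, because the virtual class in degree zero is a polynomial in
Hodge classes and Chern classes of $V$.

\subsection{Complete intersections}
The main result is proved at the end of \S\ref{sec-adjunction}.

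\begin{theorem}\label{main}
Let $Y$ have property \textup{(T)}. Let $H_1,\dots,H_c$ be very ample on $Y$
and let $k_1,\dots,k_c\ge2$. Let $X\subset Y$ be a smooth complete
intersection of divisors in $|k_1H_1|,\dots,|k_cH_c|$. If $\dim X\ge3$, then
$X$ has property \textup{(T)}.
\end{theorem}

\subsection{Ample divisors}
Most cases of Theorem~\ref{main} will follow from the next statement.

\begin{theorem}\label{ample}
Let $Y$ have property \textup{(T)}, let $X\subset Y$ be a smooth ample divisor
of dimension $n\ge3$, and put $L=\cO_Y(X)$. Suppose that
\[
2K_X+(n-3)L|_X-\sum_ia_iF_i
\]
is nef, where $a_i\ge0$ and the $F_i\subset X$ are smooth connected divisors
with property \textup{(T)}. The sum may be empty. Then $X$ has property
\textup{(T)}.
\end{theorem}

If $N=\dim Y$, then the adjunction formula gives
\begin{equation}\label{adj}
2K_X+(n-3)L|_X=\big(2K_Y+(N-2)L\big)|_X .
\end{equation}
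This class vanishes for the quintic threefold, the quartic fourfold and the
cubic sevenfold.

\begin{corollary}\label{cor}
Let $Y$ be a toric variety or a rational homogeneous space, or more generally
any variety with property \textup{(T)}, and let $N=\dim Y$. Let $X$ be a
smooth complete intersection of dimension at least three of very ample
divisors $L_1,\dots,L_c$. Then $X$ has property \textup{(T)} in each of the
following cases.
\begin{enumerate}
\item Each $L_i$ is a multiple $k_iH_i$ of a very ample class with $k_i\ge2$.
\item Each $2K_Y+(N-2)L_i$ is nef.
\item $Y$ is a full flag variety $G/B$ of any type with $N\ge6$.
\end{enumerate}
\end{corollary}

In the toric case no triangulation of the Newton polytopes is required.

\section{Tautological classes}

\subsection{Known results}
We use the following four facts.
\begin{enumerate}
\item[(K1)] Property (T) holds for toric varieties and rational homogeneous
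spaces \cite{GP1}, for curves \cite{Ja}, and for complete intersections in
projective space \cite[Theorem~E]{ABPZ}.

\item[(K2)] If $V$ has (T), then so does the projectivization of any vector
bundle on $V$. If $V$ and a subvariety $Z$ have (T), then so does $\Bl_ZV$.
See \cite{Fan,HLR,MP} and the introductions of \cite{ABPZ,MR}.

\item[(K3)] Consider a projective degeneration over a curve with smooth total
space and reduced simple normal crossings special fibre. If all strata of the
special fibre have (T), then so does the general fibre \cite[Theorem~C]{MR}.

\item[(K4)] Let $F$ have (T) and let $M$ be a line bundle on $F$. The
descendant Gromov--Witten classes of $\PP(M\oplus\cO_F)$ relative to one of
its two distinguished sections are tautological. This is the form of
\cite[Theorem~1]{MP} for classes; see \cite{ABPZ,MR}.
\end{enumerate}
In \cite{MR} the base is proper and all fibres are semistable. This can be
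arranged by semistable reduction after a base change that is \'etale over the
special point. Relative and logarithmic classes of a smooth pair agree by
\cite{AMW}.

\begin{lemma}\label{birational}
If $Z$ and $\Bl_ZV$ have \textup{(T)}, then so does $V$. In dimension at most
three, \textup{(T)} is a birational invariant.
\end{lemma}

\begin{proof}
Degenerate $V$ to the normal cone of $Z$. The strata are $\Bl_ZV$ and two
projective bundles over $Z$, so (K2) and (K3) give the first claim. In
dimension at most three, the centres in a weak factorization \cite{AKMW} are
points and curves. The second claim now follows from (K1) and (K2).
\end{proof}

\subsection{Descendants and twists}
Let $\pi$ and $f$ denote the universal curve and the universal map. A
\emph{twisted class} of $V$ is a class
\[
\st_*\Big(\Theta\cdot\prod_i\ev_i^*\gamma_i\cap[\Mbar_{g,m}(V,\beta)]^\vir\Big),
\]
where $\Theta$ is a monomial in the cotangent classes $\psi_i$ and in classes
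$\ch_j(R\pi_*f^*M)$ for line bundles $M$ on $V$. The following lemma is
standard. We recall the proof to keep track of the degree.

\begin{lemma}\label{twisted}
If $V$ has $(\mathrm T_e)$, then its twisted classes of degree at most $e$ are
tautological.
\end{lemma}

\begin{proof}
By Grothendieck--Riemann--Roch \cite{CG}, the cap product of
$\ch_j(R\pi_*f^*M)$ with the virtual class is a sum of terms of three kinds.
Each is a monomial in cotangent and evaluation classes capped with a virtual
class. It lives on the moduli space itself, or is pushed forward from the
space with one more marking, or is pushed forward from a space of maps with a
chosen node.

When a marking is forgotten, $R\pi_*f^*M$ pulls back to itself, and $\psi_i$
pulls back to $\psi_i$ minus the $i$th section. At a chosen node,
$R\pi_*f^*M$ becomes the sum of the complexes of the pieces minus the fibre of
$f^*M$ at the node. Use the splitting axiom \cite{Be1} and induction on the
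number of factors $\ch_j$. We are reduced to monomials in the $\psi_i$, in
degrees at most $e$.

By \cite{KM}, we have $\psi_i=\st^*\psi_i+D_i$. The virtual divisor $D_i$
splits off a two-pointed genus zero curve of positive degree which carries the
$i$th marking. A term containing $D_i$ is therefore a descendant class of
smaller degree. Induction on the degree, and then on the number of cotangent
factors, completes the proof.
\end{proof}

\section{Graphs and fixed loci}\label{sec-graphs}

In this section and the next, $\iota\colon X\to Y$ is a smooth ample divisor
of dimension $n\ge3$. Degrees are measured by $L=\cO_Y(X)$. By the Lefschetz
hyperplane theorem, $H_2(X,\ZZ)=H_2(Y,\ZZ)$ and $\iota^*$ is surjective in
cohomological degrees below $n$. By hard Lefschetz on $X$, it is also
surjective in degrees above $n$. It therefore suffices to study the classes
\begin{equation}\label{class}
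\Omega=\Omega^X_{g,\beta}
(\iota^*\alpha_1,\dots,\iota^*\alpha_a,\delta_1,\dots,\delta_b),
\qquad \alpha_i\in H^*(Y),\quad\delta_j\in H^n(X).
\end{equation}
We put $d=L\cdot\beta$ and assume $d>0$.

\subsection{The torus action}
Let $W=\Bl_{X\times\{0\}}(Y\times\PP^1)$, with projection $p\colon W\to Y$ and
exceptional divisor $\epsilon\colon P\to W$. The projection $q\colon P\to X$
is a $\PP^1$-bundle. Let $\CC^*$ act on $\PP^1$ with tangent weight $t$ at
$0$. The induced action on $W$ has three fixed components:
\begin{itemize}
\item the fibre $Y_\infty$ over $\infty$, with trivial normal bundle of weight
$-t$;
\item the strict transform $Y_0\cong Y$ of $Y\times\{0\}$, with normal bundle
$L^{-1}$ of weight $t$;
\item the intersection $X_*\cong X$ of $P$ with the strict transform of
$X\times\PP^1$, whose normal bundle is the sum of $\cO_X$ of weight $t$ and
$L|_X$ of weight $-t$.
\end{itemize}
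Indeed, let $s$ be a local equation of $X$ and $u$ the coordinate on $\PP^1$.
Then $Y_0$ is cut out by $u/s$, and $X_*$ by $u$ and $s/u$. Near $X_*$ the
divisor $P$ has equation $u=0$. Consequently the equivariant class
$\epsilon_*q^*\delta$ restricts to
\begin{equation}\label{restrict}
0\ \text{ on }Y_\infty,\qquad \iota_*\delta\ \text{ on }Y_0,\qquad
t\,\delta\ \text{ on }X_*.
\end{equation}

Let $\tilde\beta\in H_2(W,\ZZ)$ be the image of $\beta$ under
$Y=Y_\infty\subset W$. The equivariant push-forward
\begin{equation}\label{polynomial}
\Xi=\st_*\Big(\prod_{i=1}^a\ev_i^*p^*\alpha_i
\prod_{j=1}^b\ev_{a+j}^*\epsilon_*q^*\delta_j
\cap[\Mbar_{g,a+b}(W,\tilde\beta)]^\vir\Big)
\end{equation}
lies in $H^*(\Mbar_{g,a+b})[t]$, since the moduli space is proper. We compute
it by virtual localization \cite{GP1}, following \cite{FL}.

\subsection{The fixed loci}
A connected curve of class $\tilde\beta$ lies in a fibre of $W\to\PP^1$. A
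fixed stable map thus goes to $Y_\infty$ or to $Y_0\cup P$. In $Y_0\cup P$,
the invariant irreducible curves that are not pointwise fixed are the fibres
of $q$. They join $Y_0$ to $X_*$. Their tangent weights are positive at $Y_0$
and negative at $X_*$, so no node between two of them has a smoothing of
weight zero.

The fixed loci over $0$ are therefore indexed by connected bipartite graphs
$\Gamma$. A vertex $v$ carries a component $Z_v\in\{Y_0,X_*\}$, a genus $g_v$,
a curve class $\beta_v$ and a set of markings. An edge $e$ carries the degree
$w_e\ge1$ of a cover of a fibre of $q$. Let $M_v$ be the space of stable maps
to $Z_v$ with these data and one further marking for each adjacent edge. If
the data are unstable, put $M_v=Z_v$. Up to finite groups, the fixed locus is
the fibre product
\begin{equation}\label{square}
\begin{CD}
M_\Gamma @>>> \prod_vM_v\\
@VVV @VVV\\
\prod_eX @>{\Delta}>> \prod_e(Y\times X),
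\end{CD}
\end{equation}
where $\Delta$ is $(\iota,\mathrm{id})$ in each factor. Its virtual class is
$\Delta^!\prod_v[M_v]^\vir$.

By the normalization sequence, the inverse Euler class of the virtual normal
bundle is a product over vertices, edges and nodes. A stable vertex
contributes $1/e(R\pi_*f^*N_{Z_v/W})$. The other factors are Laurent
polynomials in $t$ whose coefficients are polynomials in $c_1(L)$ and in the
cotangent classes at the nodes. Insert the K\"unneth decomposition of the
class of $X$ in $Y\times X$ at each edge. Then every coefficient of the
contribution of $\Gamma$ is a linear combination of classes glued from twisted
classes of the $Z_v$ in the curve classes $\beta_v$.

\begin{lemma}\label{smaller}
Unless $\Gamma$ is a single vertex over $X_*$, every vertex $v$ over $X_*$ has
$L\cdot\beta_v<d$.
\end{lemma}

\begin{proof}
The divisor $P$ has degree $0$ on $\tilde\beta$ and on curves in $X_*$. It has
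degree $-1$ on a fibre of $q$, and it restricts to $L$ on $Y_0$. Hence
\[
\sum_ew_e=\sum_{v:\,Z_v=Y_0}L\cdot\beta_v .
\]
If $\Gamma$ has an edge, the right hand side is positive. The claim follows
from $\sum_vL\cdot\beta_v=d$, in which all terms are nonnegative.
\end{proof}

\begin{proposition}\label{large}
Suppose that $Y$ has \textup{(T)} and $X$ has $(\mathrm T_{d-1})$. If
$d>2g-2+b$, then the class \eqref{class} is tautological.
\end{proposition}

\begin{proof}
The single vertex over $X_*$ has fixed locus $\Mbar_{g,a+b}(X,\beta)$. On it,
$R\pi_*\cO$ and $R\pi_*f^*L$ have ranks $1-g$ and $d+1-g$. By
\eqref{restrict}, its contribution to $\Xi$ is
\[
t^b\,t^{g-1}(-t)^{g-1-d}\big(\Omega+O(t^{-1})\big).
\]
The contributions of $Y_\infty$ and of all other graphs have tautological
coefficients, by Lemmas~\ref{twisted} and~\ref{smaller}. The exponent
$2g-2+b-d$ is negative, so the corresponding coefficient of the polynomial
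\eqref{polynomial} vanishes. Thus $\pm\Omega$ is a sum of tautological
classes.
\end{proof}

\section{Classes of small degree}

\begin{lemma}\label{rigid}
Let $V$ be a variety and $\beta\ne0$. If $\Mbar_{g,0}(V,\beta)$ has virtual
dimension at most zero, then all classes
$\Omega^V_{g,\beta}(\gamma_1,\dots,\gamma_m)$ are tautological.
\end{lemma}

\begin{proof}
The virtual class of $\Mbar_{g,m}(V,\beta)$ is the flat pull-back of that of
$\Mbar_{g,0}(V,\beta)$, which is zero or a rational combination of points. So
we may replace it by the fundamental class of the fibre over one stable map
$f\colon C\to V$.

The configurations of $m$ distinct smooth points of $C$ form a dense reduced
open subset of this fibre. Its irreducible components correspond to the ways
of distributing the markings among the components $C_v$ of the normalization
of $C$. Fix such a distribution. Let $g_v$ be the genus of $C_v$, and let
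$m_v$ count its markings together with its points over nodes of $C$.

The space $\Mbar_{g_v,m_v}(C_v,1)$ is the Fulton--MacPherson space of $m_v$
points on $C_v$. It is smooth of the expected dimension. Require the markings
that correspond to nodes to map to the given points of $C_v$. The product over
$v$ of these loci maps birationally onto our component, by gluing the domains
and composing with $f$. The contribution of the component is therefore glued
from the classes
\[
\Omega^{C_v}_{g_v,1}(\pt,\dots,\pt,f^*\gamma_{i_1},f^*\gamma_{i_2},\dots).
\]
These are tautological by (K1).
\end{proof}

\begin{proposition}\label{small}
Suppose that $(2K_X+(n-3)L)\cdot\beta\ge0$ and $0<d\le2g-2+b$. Then the class
\eqref{class} is tautological. It is zero if $b>0$ or if the first inequality
is strict.
\end{proposition}

\begin{proof}
Consider the homology class
\[
z=\prod_{j=1}^b\ev_j^*\delta_j\cap[\Mbar_{g,b}(X,\beta)]^\vir .
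\]
Since $n\ge3$, the hypotheses give
$-2K_X\cdot\beta\le(n-3)d\le(n-3)(2g-2+b)$. Hence the real dimension of $z$ is
\[
(n-3)(2-2g)-2K_X\cdot\beta+2b-nb\ \le\ (n-3)b+2b-nb\ =\ -b .
\]
The class $\Omega$ is obtained from $z$ by flat pull-back to
$\Mbar_{g,a+b}(X,\beta)$, cap product with the $\alpha_i$, and push-forward.
It therefore vanishes if $b>0$ or if the inequality is strict. If $b=0$, the
virtual dimension of $\Mbar_{g,0}(X,\beta)$ is at most zero, and
Lemma~\ref{rigid} applies.
\end{proof}

\section{From absolute to relative classes}

Let $X$ be a variety with a fixed ample class, and let $F\subset X$ be a smooth
connected divisor with property (T). We need a version of the comparison
between absolute and relative theories \cite{MP,HLR} that applies to classes
and respects a bound on the degree. We adapt the triangularity argument of
those papers.

\subsection{The degeneration}
The special fibre of $\Bl_{F\times\{0\}}(X\times\mathbb A^1)$ is $X\cup_FQ$,
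where $Q\to F$ is a $\PP^1$-bundle. The strict transform of
$F\times\mathbb A^1$ meets the special fibre in a section $F_0\subset Q$
disjoint from $X$. We push the cycle version of the degeneration formula
\cite[Theorem~1.5]{KLR} forward to the moduli space of curves. This writes a
Gromov--Witten class of $X$ as a sum over connected bipartite graphs with
positive coefficients. Each term is glued from relative classes of $(X,F)$ and
$(Q,F)$, with the diagonal of $F$ inserted at the edges.

We speak of $X$-vertices and $Q$-vertices, and we measure degrees after
projection to $X$. The classes at $Q$-vertices are tautological by (K4). At an
$X$-vertex $v$, the weights of the adjacent edges add up to $F\cdot\beta_v$.
In particular, if the total class is nonzero, then so is every such $\beta_v$.

\subsection{Relative classes}
Let $\beta\ne0$, and let $\mu=(\mu_1,\dots,\mu_\ell)$ be positive integers
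with sum $|\mu|\le F\cdot\beta$. Consider connected genus $g$ maps to $(X,F)$
of class $\beta$ with the following markings:
\begin{itemize}
\item $a$ interior markings, with insertions $\gamma_i\in H^*(X)$;
\item $\ell$ relative markings of contact orders $\mu_j$, with insertions
$\eta_j\in H^*(F)$;
\item $F\cdot\beta-|\mu|$ relative markings of contact order one, with no
insertion.
\end{itemize}
Let $R_{g,\beta}(\gamma\,|\,\mu,\eta)\in H^*(\Mbar_{g,a+\ell})$ be the
resulting class, with the markings of the third kind forgotten. The classes at
$X$-vertices are those with $|\mu|=F\cdot\beta$.

\begin{lemma}\label{relative}
If $X$ has $(\mathrm T_e)$, then $R_{g,\beta}(\gamma\,|\,\mu,\eta)$ is
tautological whenever $\deg\beta\le e$.
\end{lemma}

\begin{proof}
We use lexicographic induction on $(\deg\beta,g,a,|\mu|)$. Let
$\nu\colon F\to X$ be the inclusion. Consider the absolute class of $X$ in
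genus $g$ and class $\beta$ with the insertions $\gamma_1,\dots,\gamma_a$ and
with $\ell$ further \emph{special} markings carrying
$\psi^{\mu_j-1}\ev^*(\nu_*\eta_j)$. It is tautological by
Lemma~\ref{twisted}.

Apply the degeneration formula. Extend the $\gamma_i$ by pull-back from $X$,
and extend the $\nu_*\eta_j$ along the strict transform of
$F\times\mathbb A^1$. All special markings then lie on $Q$-vertices. By
induction, a term is tautological unless it has an $X$-vertex of class $\beta$
and genus $g$ that carries all $a$ interior markings. In that case every other
vertex is a $Q$-vertex of genus zero, with a single edge, whose class is a
multiple of the fibre of $Q\to F$.

Take such a $Q$-vertex. Let $w$ be the weight of its edge and $I$ its set of
special markings. Its moduli space has virtual dimension $\dim F+w-1+|I|$. The
$\eta_j$ are pulled back from $F$, so we set them aside. Capping with
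$\prod_{j\in I}\psi_j^{\mu_j-1}\ev_j^*[F_0]$ leaves a cycle of dimension
\[
\dim F+w-1+|I|-\sum_{j\in I}\mu_j .
\]
This cycle enters the formula through its push-forward to $F$ if $|I|\le1$,
and to $F\times\Mbar_{0,|I|+1}$ if $|I|\ge2$. The push-forward can be nonzero
only in the following cases:
\[
I=\emptyset,\ w=1;\qquad I=\{j\},\ w\le\mu_j;\qquad
|I|\ge2,\ w<\sum_{j\in I}\mu_j .
\]
In the first case it equals $[F]$, and the edge gives a marking of the third
kind on the $X$-vertex.

Let $\mu'$ be the list of weights at the vertices with $I\neq\emptyset$. We
have shown that $|\mu'|\le|\mu|$. If the inequality is strict, the term is
tautological by induction. If equality holds, each special marking is alone on
a vertex of weight $\mu_j$. The push-forward at that vertex is $[F]/\mu_j!$,
by the genus zero one-point invariant of $(\PP^1,\infty)$ \cite{OP}. These
terms add up to a nonzero multiple of $R_{g,\beta}(\gamma\,|\,\mu,\eta)$,
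which is therefore tautological.
\end{proof}

\begin{proposition}\label{negative}
Suppose that $F\cdot\beta<0$ and that $X$ has $(\mathrm T_{d-1})$, where
$d=\deg\beta$. Then all classes $\Omega^X_{g,\beta}(\gamma_1,\dots,\gamma_m)$
are tautological.
\end{proposition}

\begin{proof}
Apply the degeneration formula. Every $X$-vertex satisfies
$F\cdot\beta_v\ge0$, so the effective class $\beta-\beta_v$ is nonzero. Thus
$\deg\beta_v\le d-1$, and Lemma~\ref{relative} applies to each of these
vertices.
\end{proof}

\section{Ample divisors}

\begin{proof}[Proof of Theorem~\ref{ample}]
We prove $(\mathrm T_d)$ for $X$ by induction on the $L$-degree $d$, starting
from $(\mathrm T_0)$. Let $\Omega$ be a class \eqref{class} of degree $d>0$.
If $F_i\cdot\beta<0$ for some $i$, apply Proposition~\ref{negative}. Otherwise
the hypothesis gives $(2K_X+(n-3)L)\cdot\beta\ge0$. Then apply
Proposition~\ref{large} if $d>2g-2+b$, and Proposition~\ref{small} if
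$d\le2g-2+b$.
\end{proof}

\begin{remark}
Suppose that $2K_X+(n-3)L|_X$ is ample. Then all classes in
Proposition~\ref{small} vanish. Whether or not $Y$ has (T), the relation of
\S\ref{sec-graphs} then computes every Gromov--Witten class of $X$. The input
consists of the Gromov--Witten classes of $Y$, the map of rings
$H^*(Y)\to H^*(X)$, the intersection pairings and the Chern classes.
\end{remark}

\section{The exceptions from adjunction theory}\label{sec-adjunction}

\subsection{The classification}
We use the following theorem of Fujita, Ionescu and Sommese; see
\cite{Fu2,Io} and \cite[Chapter~7]{BS}.

\begin{theorem}\label{classification}
Let $Y$ have dimension $N\ge4$ and let $H$ be very ample on $Y$. Then one of
the following holds.
\begin{enumerate}
\item[(a)] In the embedding by $H$, the variety $Y$ is a linear space, a
quadric, a cubic hypersurface, or a complete intersection of two quadrics.
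\item[(b)] $Y$ is the Segre variety $\PP^2\times\PP^2$ or a linear section of
$\mathrm{Gr}(2,5)\subset\PP^9$.
\item[(c)] $Y$ is a projective bundle over a smooth curve or surface, and $H$
has degree one on the fibres.
\item[(d)] $Y$ is a fibration in quadrics over a smooth curve, and $H$
restricts to their hyperplane class.
\item[(e)] There is a blow-up $\sigma\colon Y\to Y'$ of a smooth variety in a
finite, possibly empty, set of points, with exceptional divisors $E_i$, such
that $H=\sigma^*H'-\sum_iE_i$ with $H'$ ample. Moreover, either
$(Y',H')=(\PP^4,\cO(2))$ or $K_{Y'}+(N-2)H'$ is nef.
\end{enumerate}
\end{theorem}

We call $(Y,H)$ \emph{special} in the cases (a)--(d), and in case (e) with
$(Y',H')=(\PP^4,\cO(2))$. For special pairs we will prove (T) for all general
linear sections. This suffices by the following consequence of (K3), which
uses the same degeneration as \cite{ABPZ}.

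\begin{lemma}\label{linear}
If $Y$ and all its general linear sections have \textup{(T)}, then so does
every general complete intersection in $Y$ of multiples of $H$.
\end{lemma}

\begin{proof}
We use induction on the dimension of the complete intersection $X$, and then
on the product of its degrees. We may assume that $\dim X\ge2$ and that one of
the equations, say $s$, has degree $k\ge2$. Keep the other equations and
replace $s=0$ by $us=s_1s_2$. Here $u$ is a parameter, and $s_1,s_2$ are
general of degrees $1$ and $k-1$.

The special fibre is a union $X_1\cup X_2$. Near it, the total space has
ordinary double points transverse to $Z=X_1\cap X_2\cap\{s=0\}$ and is smooth
elsewhere. Blowing up the Weil divisor $X_2$ gives a projective semistable
degeneration with strata $X_1$, $\Bl_ZX_2$ and $X_1\cap X_2$. These have (T)
by induction and (K2), so (K3) applies.
\end{proof}

\subsection{Scrolls and quadric fibrations}

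\begin{lemma}\label{scroll}
Let $\mathcal E$ be a vector bundle on a surface $S$. If $\PP(\mathcal E)$ has
\textup{(T)}, then so does $S$.
\end{lemma}

\begin{proof}
Let $r\ge2$ be the rank. Resolve a rational section of the flag bundle of
$\mathcal E$ by a sequence of point blow-ups $S'\to S$. The pull-back of
$\mathcal E$ then has a filtration whose quotients are line bundles
$M_1,\dots,M_r$. Its projectivization is obtained from $\PP(\mathcal E)$ by
blowing up fibres, so it has (T). It deforms to
$\PP(M_1\oplus\dots\oplus M_r)$.

Let $C\subset S'$ be a smooth curve. Twisting one summand by $\cO(\pm C)$ is
an elementary transformation. That is, the two projective bundles have a
common blow-up, with centres that are projective bundles over $C$. By (K1),
(K2) and Lemma~\ref{birational}, this preserves (T). Every line bundle on $S'$
is a difference of two smooth curves, so $S'\times\PP^{r-1}$ has (T).

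Choose $j\ge1$ with $g+j\equiv1\pmod r$, and put $e=(r-1)(g+j-1)/r$. The class
\[
\Omega^{\PP^{r-1}}_{g,e}(1,\dots,1,\pt,\dots,\pt),
\]
with $m$ units and $j$ points, has cohomological degree zero. It is therefore
computed in the Frobenius algebra $\QQ[h]/(h^r-1)$, whose handle element is
$rh^{r-1}$, and it equals $r^g$. By the product formula \cite{Be2}, the
pull-back of $\Omega^{S'}_{g,\beta}(\gamma_1,\dots,\gamma_m)$ to
$\Mbar_{g,m+j}$ is tautological.

Forget the $j$ extra markings one at a time, multiplying each time by the
cotangent class of the marking being forgotten. This recovers a positive
multiple of the original class. So $S'$ has (T), and so does $S$ by
Lemma~\ref{birational}.
\end{proof}

\begin{lemma}\label{quadric}
A smooth divisor $V$ of relative degree two in a projective bundle over a
curve has \textup{(T)}.
\end{lemma}

\begin{proof}
We use induction on $\dim V$. If $\dim V\le2$, then $V$ is a curve or a
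birationally ruled surface. Otherwise, choose a section $\Sigma\subset V$ by
Tsen's theorem. As $V$ is smooth, $\Sigma$ meets each fibre at a smooth point.
Locally over the curve, the equation of $V$ can thus be written as
\[
x_0x_1+q(x_2,\dots,x_r)=0,\qquad\Sigma=[1:0:\dots:0].
\]
Projection from $\Sigma$ identifies $\Bl_\Sigma V$ with the blow-up of a
projective bundle over the curve along $V'=\{x_1=q=0\}$. A singular point of
$V'$ would give a singular point of $V$ with $x_0=x_1=0$. So $V'$ is smooth.
It is of the same kind as $V$ and has dimension $\dim V-2$. We conclude by
induction, (K2) and Lemma~\ref{birational}.
\end{proof}

\begin{proposition}\label{special}
If $(Y,H)$ is special and $Y$ has \textup{(T)}, then all general linear
sections of $Y$ have \textup{(T)}.
\end{proposition}

\begin{proof}
Curves, rational surfaces and rational threefolds have (T) by (K1) and
Lemma~\ref{birational}. We go through the cases of
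Theorem~\ref{classification}.

(a) The sections are complete intersections in projective space.

(b) The varieties $\PP^2\times\PP^2$ and $\mathrm{Gr}(2,5)$ are homogeneous,
and their sections of dimension two and three are rational. A smooth section
of $\mathrm{Gr}(2,5)$ of dimension $m\in\{4,5\}$ contains a plane whose
blow-up is also a blow-up of $\PP^m$ \cite{Fu1}. The centre in $\PP^m$ is a
twisted cubic for $m=4$ and a smooth cubic surface scroll for $m=5$. Now apply
(K2) and Lemma~\ref{birational}.

(c) Write $Y$ as the bundle of rank one quotients of a globally generated
bundle $\mathcal E$ on the base $B$. The base has (T) by (K1) or
Lemma~\ref{scroll}. As long as $\operatorname{rk}\mathcal E>\dim B$, a general
section of $\mathcal E$ vanishes nowhere. The corresponding hyperplane section
is then the projective bundle $\PP(\mathcal E/\cO_B)$, which has (T) by (K2).
If $\operatorname{rk}\mathcal E=\dim B=2$, the hyperplane section is a surface
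birational to $B$. Further sections are curves or points.

(d) A general hyperplane contains no fibre of positive dimension. So the
sections of dimension at least two are again fibrations in quadrics, and
Lemma~\ref{quadric} applies.

(e) Here $Y'=\PP^4$. The sections of dimension three and two are birational to
a smooth quadric and to a smooth intersection of two quadrics. Both are
rational.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
By deformation invariance, we may take the equations of $X$ to be general and
impose them one at a time. So let $X\in|kH|$ be general, with $H$ very ample,
$k\ge2$ and $N=\dim Y\ge4$. If $(Y,H)$ is special, the claim follows from
Proposition~\ref{special} and Lemma~\ref{linear}.

Otherwise we are in case (e) of Theorem~\ref{classification}, with
$K_{Y'}+(N-2)H'$ nef. From $K_Y=\sigma^*K_{Y'}+(N-1)\sum_iE_i$ we get
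\[
2K_Y+(N-2)kH-2\sum_iE_i
=2\sigma^*\big(K_{Y'}+(N-2)H'\big)+(k-2)(N-2)H,
\]
and the right hand side is nef. Each $F_i=X\cap E_i$ is a smooth hypersurface
of degree $k$ in $E_i\cong\PP^{N-1}$, so it has (T) by (K1). In view of
\eqref{adj}, Theorem~\ref{ample} applies with all $a_i=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Case (1) follows from (K1) and Theorem~\ref{main}.

For (2), we again impose general equations one at a time. By \eqref{adj},
Theorem~\ref{ample} applies to the $(j+1)$st equation if
\[
2K_Y+2(L_1+\dots+L_j)+(N-j-2)L_{j+1}
\]
is nef. The coefficients of the $L_i$ are positive and add up to $s=N-2+j$.
The class is thus a convex combination of the nef classes $2K_Y+sL_i$.

For (3), let $\rho$ be the sum of the fundamental weights. Then $-K_Y=2\rho$,
and $L-\rho$ is nef for every ample $L$. Hence
$2K_Y+(N-2)L=(N-6)\rho+(N-2)(L-\rho)$ is nef, and (2) applies.
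\end{proof}

\end{document}
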